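\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\cO{\mathcal{O}}
\def\bP{\mathbb{P}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\wt{\widetilde}
\def\Bs{\operatorname{Bs}}
\def\Pic{\operatorname{Pic}}
\def\Frac{\operatorname{Frac}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On smooth limits of Fano and Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n\geq 3$ which is a limit of hypersurfaces of degree $d\leq n+2$. We prove that, if $d$ is prime, then $X$ is a hypersurface. This answers a question of Mori for all Fano and Calabi--Yau hypersurfaces. For arbitrary $d\leq n+2$ we determine all smooth limits: they are iterated coverings of $\bP^n$ attached to the chains of divisors of $d$. The same classification holds for Fano manifolds which are merely homeomorphic to a Fano hypersurface. The main step is to show that the limit of the hyperplane system has no base points.
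\end{abstract}

\maketitle

\section{Introduction}

A small deformation of a smooth hypersurface of dimension $n\geq3$ is again a hypersurface. For specializations this fails, as Mori showed in \cite{Mor75}. Let $F$ and $G$ be general forms of degrees $ab$ and $a$ in $n+2$ variables, with $a,b\geq 2$, and consider the equations
$$
y^b=F\,,\qquad ty=G
$$
in the weighted projective space $\bP(1^{n+2},a)$. For $t\neq0$ they define a hypersurface of degree $ab$. For $t=0$ they define a smooth $b$-sheeted covering of the hypersurface $G=0$. The construction needs a composite degree, and Mori asked:
\medskip

\emph{If $n\geq3$, is every smooth projective limit of hypersurfaces of prime degree in $\bP^{n+1}$ a hypersurface?}
\medskip

The restriction on $n$ is necessary. Horikawa \cite{Hor75} found smooth limits of quintic surfaces on which the hyperplane system acquires a base point, and Griffin \cite{Gri85} wrote down equations for these and for the hyperelliptic limits of plane quintics. For plane curves the problem is related to Markov numbers, as DeVleming and Stapleton explain in \cite{DS24}. For surfaces of higher codimension see \cite{DLT26}.

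In degrees $2$ and $3$ the answer to Mori's question is positive, by the characterizations of quadrics and cubics in \cite{Bri64}, \cite{KO73} and \cite{Fuj90}. The closest earlier work is that of Ottem and Schreieder \cite{OS20}, who gave a positive answer for quintics of every dimension and for septic threefolds. We treat all degrees $d\leq n+2$ at once, that is, all hypersurfaces which are not of general type.

\begin{thm}\label{T:mori}
Let $n\geq3$ and let $d\leq n+2$ be a prime. Every smooth projective variety which is deformation equivalent to a smooth hypersurface of degree $d$ in $\bP^{n+1}$ is a hypersurface of degree $d$. In particular this holds for every smooth projective limit of such hypersurfaces.
\end{thm}

Here deformation equivalence is generated by smooth projective families over connected bases. For composite degrees one has to allow for iterations of Mori's construction.

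\begin{defin}\label{D:tower}
Let $1=a_0<a_1<\dots<a_{k+1}=d$ be integers, each dividing the next. Give degree $1$ to the variables $x_0,\dots,x_n$ and degree $a_i$ to $y_i$. A \emph{tower of degree $d$} is a smooth subscheme
$$
\{f_0=\dots=f_k=0\}\subset\bP(1^{n+1},a_0,\dots,a_k),
$$
where $f_i\in\bC[x_0,\dots,x_n,y_0,\dots,y_i]$ is homogeneous of degree $a_{i+1}$ and monic in $y_i$.
\end{defin}

Towers exist for every chain: take $f_i=y_i^{a_{i+1}/a_i}-g_i(x)$ with general forms $g_i$. A tower with $k=0$ is a hypersurface in $\bP^{n+1}$, and this is the only possibility when $d$ is prime. Theorem \ref{T:mori} is therefore a special case of the following classification.

\begin{thm}\label{T:class}
Let $n\geq3$ and $2\leq d\leq n+2$. For a smooth projective variety $X$ of dimension $n$ the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is a limit of smooth hypersurfaces of degree $d$;
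\item[(ii)] $X$ is deformation equivalent to a smooth hypersurface of degree $d$;
\item[(iii)] $X$ is a tower of degree $d$.
\end{itemize}
\end{thm}

The proof uses only the topology of $X$ and the sign of its canonical class. It thus gives a statement of the kind proved by Hirzebruch and Kodaira \cite{HK57} for projective spaces and by Brieskorn \cite{Bri64} for quadrics.

\begin{thm}\label{T:top}
Let $X$ be a smooth projective variety homeomorphic to a smooth hypersurface $Y\subset\bP^{n+1}$ of degree $d\geq2$, with $n\geq3$. Suppose that $X$ and $Y$ are both Fano, or that both have $c_1=0$. Then $X$ is a tower of degree $d$. If $d$ is prime, $X$ is a hypersurface.
\end{thm}

We do not settle Mori's question for hypersurfaces of general type. Remark \ref{R:large} records what the method gives in that range.

The paper has two parts, which we now outline.

\bigskip
\centerline{Part 1}
\medskip

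Let $L$ be the ample generator of $\Pic(X)$. As Horikawa's surfaces suggest, the difficulty is to show that $|L|$ has no base points. Fujita's theory of the $\Delta$-genus \cite{Fuj90} gives $\dim\Bs|L|\leq d-3$. This leaves more and more possibilities as $d$ grows, so we do not try to classify the base locus. We study instead the linear spaces contained in the image $Z\subset\bP^{n+1}$ of the rational map defined by $|L|$.

The simplest case shows why. Suppose that the base scheme has a reduced isolated point. The exceptional divisor over this point is mapped onto a linear space $\{u_1=u_2=0\}\subset Z$. An equation of $Z$ of least degree can then be written as $G=u_1G_1+u_2G_2$. In the section ring of $L$ this is a syzygy between $u_1$ and $u_2$, and it must be a multiple of the Koszul syzygy. But in degrees less than $\deg G$ the section ring agrees with the polynomial ring, because its Hilbert function is that of a hypersurface. Hence $G=0$, which is absurd.

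By the Lefschetz theorem, the same argument excludes all linear spaces of dimension greater than $n/2$ (Section \ref{S:linear}). Therefore a base locus must either have dimension close to $n/2$ or have large multiplicity. In both cases it absorbs a large part of the degree $L^n$. We measure this part by the Khovanskii--Teissier inequalities, and find that a base point forces $d\geq n+3$ (Section \ref{S:proof}).

\bigskip
\centerline{Part 2}
\medskip

Once $|L|$ is free, the section ring is a finite free module over a polynomial ring, and we reconstruct it by adjoining one generator at a time. This step is close to known results. Catanese and Lee \cite{CL19} describe the generically finite morphisms which deform to hypersurface embeddings in terms of iterated univariate coverings. Presentations as in Definition \ref{D:tower} also occur in the work of Liu and Xu on Fano degenerations \cite[Section 7]{LX26}. We give a short proof which does not use a family, since Theorem \ref{T:top} provides none. We then check that the varieties of Theorems \ref{T:class} and \ref{T:top} satisfy the hypotheses of Part 1.

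\part{}

\section{Numerical hypersurfaces}

We work over $\bC$. Varieties are irreducible and reduced. Let $X$ be a smooth projective variety of dimension $n\geq 3$ and let $L$ be an ample line bundle on $X$. The degree of a subvariety $T\subset X$ is $L^{\dim T}\cdot T$. We set
$$
R=\bigoplus_{m\geq0}H^0(X,mL)\,,\qquad V=R_1\,,\qquad q=\lfloor n/2\rfloor\,,\qquad h=\lceil n/2\rceil .
$$
Thus $q+h=n$ and $h\geq2$.

\begin{defin}\label{D:num}
The pair $(X,L)$ is a \emph{numerical hypersurface of degree $d\geq2$} if:
\begin{itemize}
\item[(a)] $K_X$ is numerically equivalent to $(d-n-2)L$;
\item[(b)] $R$ is Cohen--Macaulay, with Hilbert series $(1-t^d)/(1-t)^{n+2}$;
\item[(c)] every subvariety of $X$ of codimension less than $n/2$ has degree divisible by $d$.
\end{itemize}
\end{defin}

Condition (b) gives $L^n=d$ and $\dim V=n+2$. Part 1 is devoted to the following result.

\begin{thm}\label{T:free}
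If $(X,L)$ is a numerical hypersurface of degree $d\leq n+2$, then $|L|$ has no base points.
\end{thm}

Throughout Part 1, $(X,L)$ is a numerical hypersurface. No bound on $d$ is assumed unless it is stated. Condition (c) enters only through the next lemma. The use of irreducible linear sections in problems of this type goes back to \cite{KO73} and \cite{Fuj90}; see also \cite{OS20}.

\begin{lemma}\label{L:regular}
Let $u_1,\dots,u_k\in V$ be linearly independent.
\begin{itemize}
\item[(i)] If $k\leq h$, they form a regular sequence in $R$. If $k<h$, they generate a prime ideal.
\item[(ii)] If they vanish on a subvariety $T\subset X$ of codimension $m<h$, then $k\leq m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $1\leq k\leq h$. By induction, $R/(u_1,\dots,u_{k-1})$ is a Cohen--Macaulay domain. Its part of degree one is $V/\langle u_1,\dots,u_{k-1}\rangle$, so $u_k$ is non-zero in it. Hence the sequence is regular, and $R'=R/(u_1,\dots,u_k)$ is Cohen--Macaulay. The scheme $X'=\{u_1=\dots=u_k=0\}$ has pure codimension $k$ and degree $d$.

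Now let $k<h$, that is, $k<n/2$. By (c), each component of $X'$ has degree at least $d$. So $X'$ is irreducible and generically reduced. The same holds for $\operatorname{Spec}R'$, which is a $\bC^*$-bundle over $X'$ away from the vertex. Since $R'$ has no embedded primes, it is a domain.

(ii) Otherwise $u_1,\dots,u_{m+1}$ would be a regular sequence vanishing in codimension $m$.
\end{proof}

\section{Linear spaces in the image}\label{S:linear}

Let $Z\subset\bP^{n+1}$ be the closure of the image of the rational map defined by $V$, and put $z=\dim Z\leq n$. The variety $Z$ is non-degenerate. Its homogeneous ideal is the kernel of the natural map
$$
S:=\operatorname{Sym}V\longrightarrow R .
$$

\begin{prop}\label{P:linear}
Every linear space contained in $Z$ has dimension at most $q$.
\end{prop}

\begin{proof}
Let $G\in S$ be a non-zero form vanishing on $Z$, of least possible degree $a$. By (b) we have $\dim R_d<\dim S_d$, so that $a\leq d$. For $m<a$ the map $S_m\to R_m$ is injective, and by (b) the two spaces have the same dimension. Thus
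\begin{equation}\label{E:low}
S_m\overset{\sim}{\longrightarrow} R_m\qquad\text{for all } m<a.
\end{equation}

Suppose that $Z$ contains a linear space of dimension $q+1$. It is defined by $h$ independent linear forms $u_1,\dots,u_h$, and we can write
$$
G=\sum_{i=1}^h u_iG_i\,,\qquad G_i\in S_{a-1}.
$$
In $R$ this reads $\sum u_iG_i=0$. By Lemma \ref{L:regular} the $u_i$ form a regular sequence in $R$, so their syzygies are generated by the Koszul ones. Hence there is a skew-symmetric matrix $(c_{ij})$, with entries in $R_{a-2}$, such that
$$
G_i=\sum_j c_{ij}u_j\qquad\text{in } R_{a-1}.
$$
By \eqref{E:low} we may regard the $c_{ij}$ as elements of $S_{a-2}$, and these identities hold in $S_{a-1}$. Then $G=\sum c_{ij}u_iu_j=0$ in $S$, a contradiction.
\end{proof}

For linear spaces which cover $Z$ there is a second bound.

\begin{prop}\label{P:cover}
Suppose that the linear spaces of dimension $r$ contained in $Z$ have dense union in $Z$. Then $z-r\geq h$.
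\end{prop}

\begin{proof}
Choose a point $w\in X\setminus\Bs|L|$ whose image is a smooth point of $Z$ lying on such a linear space $\Lambda$. Near that point, $\Lambda$ is cut out in $Z$ by $z-r$ equations. Let $T$ be the closure of a component through $w$ of the preimage of $\Lambda$. Then $T$ has codimension $m\leq z-r$ in $X$. The linear equations of $\Lambda$ vanish on $T$, and their number is $n+1-r>m$. Lemma \ref{L:regular}(ii) gives $m\geq h$.
\end{proof}

\section{A digression on mixed degrees}\label{S:mixed}

We recall the Khovanskii--Teissier inequalities. Let $A$ and $B$ be nef Cartier divisors on a projective variety of dimension $m$, and put $s_i=A^{m-i}\cdot B^i$. Then
\begin{equation}\label{E:KT}
s_j^{\,k-i}\geq s_i^{\,k-j}\,s_k^{\,j-i}\qquad\text{for } 0\leq i<j<k\leq m.
\end{equation}
For three consecutive indices this is in \cite[Section 1.6]{Laz04}. The general case follows from the concavity of $\log s_i$ when $A$ and $B$ are ample, and then by passing to the limit.

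From here until the end of Section \ref{S:exc} we assume that $\Bs|L|\neq\emptyset$. Let $\fb\subset\cO_X$ be the base ideal and let $\wt X$ be its normalized blowing-up. We have morphisms
$$
X\overset{\pi}{\longleftarrow}\wt X\overset{\varphi}{\longrightarrow}Z,
$$
and $(\pi,\varphi):\wt X\to X\times Z$ is finite. We write $L$ also for $\pi^*L$, and we set $M=\varphi^*\cO(1)$. Then
$$
\fb\cdot\cO_{\wt X}=\cO_{\wt X}(-D)\,,\qquad D=\sum m_EE\,,\qquad L=M+D,
$$
where the $E$ are the irreducible components of $\pi^{-1}(\Bs|L|)$. For each $E$ we put
$$
e_i(E)=L^{n-1-i}\cdot M^i\cdot E\,,\qquad l(E)=n-1-\dim\pi(E)\,,\qquad u(E)=\dim\varphi(E).
$$
If $x\in\pi(E)$ is general, the fibre $E_x$ has pure dimension $l(E)$. So does $\varphi(E_x)$, because $\varphi$ is finite on $E_x$.

\begin{lemma}\label{L:ends}
Write $l=l(E)$ and $u=u(E)$. Then $l\leq u$, and $e_i(E)>0$ if and only if $l\leq i\leq u$. Moreover, for general $x\in\pi(E)$,
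$$
e_l(E)\geq\deg\varphi(E_x)\,,\qquad e_u(E)\geq\deg\varphi(E).
$$
\end{lemma}

\begin{proof}
The projection formula gives $e_i(E)=0$ for $i<l$ and for $i>u$. It also gives
$$
e_l(E)=\deg\pi(E)\cdot(M^l\cdot E_x)\,,\qquad e_u(E)=\deg\varphi(E)\cdot(L^{n-1-u}\cdot F),
$$
where $F$ is a general fibre of $E\to\varphi(E)$. Since $\varphi$ is finite on $E_x$ and $\pi$ is finite on $F$, we obtain the two inequalities. In particular both numbers are positive, so $l\leq u$. The intermediate ones are positive by \eqref{E:KT}.
\end{proof}

Now set $d_i=L^{n-i}\cdot M^i$ for $0\leq i\leq n$, set $d_{n+1}=0$, and let $\delta_i=d_i-d_{i+1}$. We have $d_i>0$ exactly for $i\leq z$. Therefore
\begin{equation}\label{E:sum}
d=\delta_0+\dots+\delta_z\,,\qquad\text{and}\qquad \delta_i=\sum_E m_E\,e_i(E)\quad\text{for } i<n.
\end{equation}
This is the usual decomposition of an intersection product along distinguished varieties (cf. \cite{Ful98}). Finally we put
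$$
\lambda=\min_E l(E)=n-1-\dim\Bs|L|.
$$

\begin{lemma}\label{L:positive}
We have $h-1\leq\lambda\leq z$ and $\lambda<n$. Moreover $\delta_i>0$ for $\lambda\leq i\leq z$.
\end{lemma}

\begin{proof}
The base locus is non-empty, and by Lemma \ref{L:regular} its codimension is at least $h$. So $h-1\leq\lambda<n$. By Lemma \ref{L:ends} we have $\delta_\lambda>0$. Hence $\lambda\leq z$ and $d_{\lambda+1}/d_\lambda<1$. By \eqref{E:KT} on $\wt X$, the ratios $d_{i+1}/d_i$ are non-increasing for $i\leq z$. They are thus less than $1$ for $\lambda\leq i\leq z$.
\end{proof}

\section{The exceptional divisors}\label{S:exc}

Let $x$ be a base point. After trivializing $L$ near $x$, we have a linear map $V\to\fm_x/\fm_x^2$. Let $r(x)$ be its rank and let $V_x$ be its kernel, the space of sections singular at $x$. The linear forms in $V_x$ define a linear space
$$
\Lambda_x\subset\bP^{n+1},\qquad\dim\Lambda_x=r(x)-1,
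$$
which is empty if $r(x)=0$.

\begin{lemma}\label{L:cone}
\begin{itemize}
\item[(i)] For every $p\in\varphi(\pi^{-1}(x))$, the linear span of $\Lambda_x$ and $p$ is contained in $Z$.
\item[(ii)] If $m_E=1$, a general point of $\varphi(E)$ lies on a linear space of dimension $l(E)$ contained in $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $r=r(x)$. Choose a basis $v_1,\dots,v_r,u_1,\dots,u_k$ of $V$ such that the $u_j$ span $V_x$. The functions $v_1,\dots,v_r$ are part of a system of local coordinates at $x$. Let $\tilde x\in\pi^{-1}(x)$ be a point with $\varphi(\tilde x)=p$. Take an analytic arc through $\tilde x$ not contained in $D$, and let $\gamma(\tau)$ be its image in $X$. If $\nu\geq1$ is the order of $\fb$ along $\gamma$, then
$$
v_i(\gamma)=\alpha_i\tau^\nu+O(\tau^{\nu+1})\,,\qquad u_j(\gamma)=\beta_j\tau^\nu+O(\tau^{\nu+1})\,,\qquad p=[\alpha:\beta].
$$
For $c\in\bC^r$, let $\gamma_c$ be the arc obtained from $\gamma$ by adding $c_i\tau^\nu$ to the coordinate $v_i$, for each $i$, and leaving the other coordinates unchanged. Since $u_j\in\fm_x^2$, we have
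$$
u_j(\gamma_c)=u_j(\gamma)+O(\tau^{\nu+1}).
$$
So, whenever $(\alpha+c,\beta)\neq0$, the image of $\gamma_c$ in $Z$ tends to $[\alpha+c:\beta]$. These points are dense in the span of $\Lambda_x$ and $p$.

(ii) Let $\tilde x$ be a general point of $E$ and let $x=\pi(\tilde x)$. Both $\wt X$ and $D$ are smooth at $\tilde x$, so an arc transverse to $E$ has $\nu=1$. The $u_j$ vanish to order at least two along any arc through $x$. Hence $\beta=0$, that is, $\varphi(\tilde x)\in\Lambda_x$. It follows that $\varphi(E_x)\subset\Lambda_x$ for general $x\in\pi(E)$, and so $\dim\Lambda_x\geq l(E)$. By (i), $\Lambda_x\subset Z$.
\end{proof}

We can now turn Proposition \ref{P:linear} into lower bounds for the numbers $\delta_i$. We begin with the first non-zero one.

\begin{lemma}\label{L:first}
Let $W$ be a component of $\Bs|L|$ of maximal dimension, let $x\in W$ be general, and put $r=r(x)$. Then:
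\begin{itemize}
\item[(i)] $\delta_\lambda\geq2^{\lambda+1-r}$;
\item[(ii)] if $\lambda>q$, then $\delta_\lambda\geq2^{\lambda+1-q}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The number $\delta_\lambda=L^{\dim W}\cdot M^\lambda\cdot D$ is the sum, over the components $W'$ of $\Bs|L|$ of maximal dimension, of $\deg W'$ times the Samuel multiplicity of $\fb$ in $\cO_{X,W'}$ (see \cite[Section 4.3]{Ful98}). The local ring $(\cO_{X,W},\fm)$ is regular of dimension $\lambda+1$, and the image of $\fb$ in $\fm/\fm^2$ has dimension $r$. Hence
$$
\fb\,\cO_{X,W}\subset(v_1,\dots,v_r)+\fm^2,
$$
where $v_1,\dots,v_r$ are part of a regular system of parameters. The ideal on the right has multiplicity $2^{\lambda+1-r}$, so $\fb$ has at least this multiplicity.

(ii) Take $E$ with $\pi(E)=W$. Then $\varphi(E_x)$ has dimension $\lambda>q$. On the other hand $\dim\Lambda_x\leq q$, by Lemma \ref{L:cone}(i) and Proposition \ref{P:linear}. So there is a point $p\in\varphi(E_x)\setminus\Lambda_x$. The span of $\Lambda_x$ and $p$ has dimension $r$ and lies in $Z$. Thus $r\leq q$, and we conclude by (i).
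\end{proof}

\begin{lemma}\label{L:two}
If $\lambda\leq i<z$ and $i>q$, then $\delta_i\geq2$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:positive} and \eqref{E:sum}, there is an $E$ with $l(E)\leq i\leq u(E)$. By Proposition \ref{P:linear}, every subvariety of $Z$ of dimension greater than $q$ has degree at least two.

If $i=l(E)$, this gives $e_i(E)\geq\deg\varphi(E_x)\geq2$. If $i>l(E)$, we use $e_{u(E)}(E)\geq\deg\varphi(E)\geq2$ and $e_{l(E)}(E)\geq1$. By \eqref{E:KT} on $E$, the integer $e_i(E)$ is then greater than one.
\end{proof}

\begin{cor}\label{C:count}
If $\lambda<z$, then
$$
d\geq\delta_z+2(z-q)-1.
$$
\end{cor}

\begin{proof}
We may assume $z>q$, since $d\geq\delta_z$. If $\lambda\leq q$, then $\delta_q\geq1$ and $\delta_i\geq2$ for $q<i<z$. Hence
$$
d-\delta_z\geq1+2(z-q-1).
$$
If $\lambda=q+m$ with $m\geq1$, then $\delta_\lambda\geq2^{m+1}>2m+1$ by Lemma \ref{L:first}, and $\delta_i\geq2$ for $\lambda<i<z$. Hence
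$$
d-\delta_z>2m+1+2(z-q-m-1).
$$
In both cases the right-hand side equals $2(z-q)-1$.
\end{proof}

\section{Proof of Theorem \ref{T:free}}\label{S:proof}

We distinguish three cases, according to the dimension of $Z$.

\begin{prop}\label{P:cases}
Let $(X,L)$ be a numerical hypersurface of degree $d$, and suppose that $|L|$ has a base point.

\smallskip
A) If $z=\lambda$, then $d\geq2^{h+1}$.

\smallskip
B) If $\lambda<z<n$, then $d\geq2h+3$.

\smallskip
C) If $z=n$, then $d\geq n+3$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:free}, granting Proposition \ref{P:cases}]
Suppose that $|L|$ has a base point. By Lemma \ref{L:positive}, one of the three cases occurs. Since $h\geq2$, we have $2^{h+1}\geq2h+3\geq n+3$. So $d\geq n+3$ in every case, against the hypothesis.
\end{proof}

\subsection{The case $z=\lambda$}

Take $W$, $x$ and $r$ as in Lemma \ref{L:first}, and take $E$ with $\pi(E)=W$. The closed subset $\varphi(E_x)\subset Z$ has dimension $z$, so it equals $Z$. Since $Z$ is non-degenerate, it is not contained in $\Lambda_x$. By Lemma \ref{L:cone}(i), every point of $Z\setminus\Lambda_x$ lies on a linear space of dimension $r$ contained in $Z$. Proposition \ref{P:cover} gives $\lambda-r\geq h$. By Lemma \ref{L:first}(i),
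$$
d\geq\delta_\lambda\geq2^{h+1}.
$$
This proves A).

\subsection{The case $\lambda<z<n$}

Here $\delta_z>0$ and $z<n$. By \eqref{E:sum} and Lemma \ref{L:ends}, there is an $E$ with $\varphi(E)=Z$. As $Z$ is non-degenerate of codimension $n+1-z$, we have
$$
e_z(E)\geq\deg Z\geq n+2-z.
$$
If $m_E\geq2$, Corollary \ref{C:count} gives
$$
d\geq2(n+2-z)+2(z-q)-1=2h+3.
$$

Suppose now that $m_E=1$. By Lemma \ref{L:cone}(ii) and Proposition \ref{P:cover}, we have $z-l(E)\geq h$. Since $z\leq n-1$ and $l(E)\geq\lambda\geq h-1$, this is only possible if
$$
n=2h\,,\qquad z=2h-1\,,\qquad l(E)=h-1.
$$
So $Z$ has codimension two. If it had degree three, it would be a rational normal scroll, possibly singular, by the classification of varieties of minimal degree \cite{EH87}. It would then be covered by linear spaces of dimension $z-1$, which Proposition \ref{P:cover} forbids. Thus $e_{2h-1}(E)\geq4$.

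We also have $e_{h-1}(E)\geq1$. By \eqref{E:KT}, each of the $h-1$ numbers $e_h(E),\dots,e_{2h-2}(E)$ is at least two. Therefore
$$
d\geq\sum_i e_i(E)\geq1+2(h-1)+4=2h+3.
$$
This proves B).

\subsection{The case $z=n$}

Now $Z$ is a hypersurface of degree $a\geq2$, and $\delta_n=M^n=a\deg\varphi$. Since $\lambda<n$, Corollary \ref{C:count} gives
\begin{equation}\label{E:last}
d\geq a\deg\varphi+2h-1.
\end{equation}
If $a\deg\varphi\geq4$ we are done. Otherwise $\varphi$ is birational, $a$ is $2$ or $3$, and \eqref{E:last} gives $d\geq n+1$.

Let $X'\to\wt X$ be a resolution, and let $C\subset X'$ be the preimage of a general plane in $\bP^{n+1}$. By Bertini's theorem $C$ is a smooth irreducible curve. It is birational to a plane curve of degree $a$. The relative canonical divisor $K_{X'/X}$ is effective and $M$ is nef. So adjunction and condition (a) give
$$
a(a-3)\geq2g(C)-2=\big(K_{X'}+(n-1)M\big)\cdot M^{n-1}\geq(d-n-2)\,d_{n-1}+(n-1)a.
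$$
As $a\in\{2,3\}$ and $n\geq3$, it follows that
$$
(n+2-d)\,d_{n-1}\geq a(n+2-a)\geq2n.
$$
If $d\geq n+2$, the left-hand side is not positive. If $d=n+1$, it equals $d_{n-1}\leq d=n+1<2n$. Both are impossible. This proves C), and completes the proof of Proposition \ref{P:cases}. \qed

\begin{rem}\label{R:large}
Let $(X,L)$ be a numerical hypersurface of any degree. If $|L|$ has base points, Lemmas \ref{L:positive} and \ref{L:first} give
$$
\lceil n/2\rceil-\log_2d\ \leq\ \dim\Bs|L|\ \leq\ \lfloor n/2\rfloor.
$$
Two things are missing for an answer to Mori's question in large degree. One must exclude base loci in this interval. One must also establish condition (b) for a smooth limit, which no longer follows from Kodaira vanishing.
\end{rem}

\part{}

\section{Towers}

\begin{prop}\label{P:tower}
Let $(X,L)$ be a numerical hypersurface of degree $d$ such that $|L|$ has no base points. Then $X$ is a tower of degree $d$.
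\end{prop}

\begin{proof}
Choose $x_0,\dots,x_n\in V$ without common zeros, and let $A=\bC[x_0,\dots,x_n]$. The ring $R$ is a normal Cohen--Macaulay domain, finite over $A$. It is therefore a graded free $A$-module. Its Hilbert series shows that it has a basis $b_0,\dots,b_{d-1}$ with $\deg b_j=j$.

We say that a graded $A$-subalgebra $T\subset R$ has \emph{type $a$} if it is free over $A$, with one generator in each of the degrees $0,\dots,a-1$. Thus $A$ has type $1$. Every type is at most $d$, and $R$ is the only subalgebra of type $d$.

\medskip
\emph{Claim.} Let $T$ have type $a<d$. Then there are an element $y\in R_a$, an integer $\mu\geq2$, and a monic homogeneous polynomial $f\in T[Y]$ of degree $\mu$ in $Y$, such that $T[y]\cong T[Y]/(f)$. In particular $T[y]$ has type $\mu a$.
\medskip

Comparing Hilbert series, we find that $T_m=R_m$ for $m<a$ and that $T_a\neq R_a$. So $T$ contains $b_0,\dots,b_{a-1}$. Comparing Hilbert series again, these elements are a basis of $T$. Hence $R/T$ is a free $A$-module. Since $\Frac T=T\otimes_A\Frac A$, it follows that $R\cap\Frac T=T$. As $R$ is normal, so is $T$.

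Take $y\in R_a\setminus T$. It is integral over the normal domain $T$. So its minimal polynomial $f$ over $\Frac T$ has coefficients in $T$, and generates the kernel of $T[Y]\to R$. The degree $\mu$ of $f$ is at least two, because $y\notin T$. Give $Y$ degree $a$. The homogeneous part of $f$ of degree $\mu a$ is monic of degree $\mu$ in $Y$ and vanishes at $y$, so it equals $f$. Finally, the elements $b_jy^i$, with $j<a$ and $i<\mu$, are an $A$-basis of $T[y]$. Their degrees are $0,\dots,\mu a-1$. This proves the Claim.

\medskip
Starting from $A$ and applying the Claim repeatedly, we obtain subalgebras of types $1=a_0<a_1<\cdots$, each type dividing the next. The process ends with $a_{k+1}=d$, and then
$$
R\cong\bC[x_0,\dots,x_n,y_0,\dots,y_k]/(f_0,\dots,f_k)
$$
with the $f_i$ as in Definition \ref{D:tower}. Since $X=\operatorname{Proj}R$, the proof is complete.
\end{proof}

The converse direction is Mori's construction, iterated.

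\begin{lemma}\label{L:deform}
Every tower of degree $d$ is a limit of smooth hypersurfaces of degree $d$.
\end{lemma}

\begin{proof}
The $f_i$ are monic, so the tower does not meet the locus $x_0=\dots=x_n=0$. It is therefore a smooth complete intersection in the smooth part of the weighted projective space. Hence the equations
$$
f_0=ty_1\,,\quad f_1=ty_2\,,\quad\dots\,,\quad f_{k-1}=ty_k\,,\quad f_k=0
$$
define a smooth projective family over a neighbourhood of $t=0$. For $t\neq0$, the first $k$ equations express $y_1,\dots,y_k$ successively as forms in $x_0,\dots,x_n,y_0$. The last one then defines a hypersurface of degree $d$ in $\bP^{n+1}$.
\end{proof}

\section{The main theorems}

It remains to verify the conditions of Definition \ref{D:num}. To determine the canonical class we follow the method of Hirzebruch and Kodaira \cite{HK57}.

\begin{lemma}\label{L:num}
Let $X$ and $Y$ be as in Theorem \ref{T:top}. Then $\Pic(X)$ is generated by an ample line bundle $L$, and $(X,L)$ is a numerical hypersurface of degree $d\leq n+2$.
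\end{lemma}

\begin{proof}
The hypothesis on $Y$ gives $d\leq n+2$. Let $H$ be the hyperplane class of $Y$, and let $i<n$. By the Lefschetz theorem, $H^i(Y,\bZ)$ is zero for $i$ odd and is generated by $H^{i/2}$ for $i$ even. Hodge theory on $X$ then gives
\begin{equation}\label{E:hodge}
H^i(X,\cO_X)=0\qquad\text{for } 0<i<n.
\end{equation}
So $\Pic(X)=H^2(X,\bZ)\cong\bZ$. Its ample generator $L$ corresponds to $\pm H$, and therefore $L^n=d$. A subvariety of codimension $k<n/2$ has class in $\bZ L^k$. This gives (c).

Write $c_1(X)=\rho L$ and put $\rho_0=n+2-d$. If both first Chern classes vanish, then $\rho=\rho_0=0$. In any case $\rho\equiv\rho_0 \pmod 2$, since $w_2$ is a homotopy invariant. Set $s=(\rho-\rho_0)/2$. By Novikov's theorem \cite{Nov65}, rational Pontryagin classes are invariant under homeomorphisms. Hence $\hat A(X)$ is the same polynomial in $L^2$ as $\hat A(Y)$ is in $H^2$. The Riemann--Roch theorem gives
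\begin{equation}\label{E:RR}
\chi(X,mL)=\int_Xe^{(m+\rho/2)L}\,\hat A(X)=\chi\big(Y,\cO_Y(m+s)\big)\qquad\text{for all } m.
\end{equation}

Suppose that $X$ and $Y$ are Fano. Then $s>-\rho_0$, and $\chi(\cO_Y(s))=\chi(\cO_X)=1$. But $\chi(\cO_Y(s))$ is zero for $-\rho_0<s<0$, and it is at least $n+2$ for $s>0$. Thus $s=0$ in all cases, which gives (a).

Since $-K_X$ is nef, Kodaira vanishing gives $H^i(X,mL)=0$ for $i>0$ and $m>0$. It also gives $H^i(X,mL)=0$ for $i<n$ and $m<0$. Together with \eqref{E:hodge}, this shows that $H^i(X,mL)=0$ for $0<i<n$ and all $m$. So $R$ is Cohen--Macaulay. By \eqref{E:RR} we also have $h^0(X,mL)=h^0(Y,\cO_Y(m))$ for $m>0$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:top}]
By Lemma \ref{L:num}, $(X,L)$ is a numerical hypersurface of degree $d\leq n+2$. By Theorem \ref{T:free}, the system $|L|$ has no base points. By Proposition \ref{P:tower}, $X$ is a tower of degree $d$. If $d$ is prime, the only chain of divisors is $1<d$, and $X$ is a hypersurface.
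\end{proof}

\begin{proof}[Proof of Theorems \ref{T:class} and \ref{T:mori}]
Clearly (i) implies (ii), and (iii) implies (i) by Lemma \ref{L:deform}.

Assume (ii), and let $Y$ be the hypersurface in question. A smooth projective family is locally trivial in the differentiable sense. The first Chern class of the fibres and the class of a relatively ample line bundle are locally constant. So $X$ is diffeomorphic to $Y$, and $c_1(X)$ is $n+2-d$ times the ample generator of $H^2(X,\bZ)$. Theorem \ref{T:top} now gives (iii).

Theorem \ref{T:mori} is the implication from (ii) to (iii) when $d$ is prime.
\end{proof}

\begin{thebibliography}{DLT26}

\bibitem[Bri64]{Bri64} E. Brieskorn, \emph{Ein Satz \"uber die komplexen Quadriken}, Math. Ann. \textbf{155} (1964), 184--193.

\bibitem[CL19]{CL19} F. Catanese and Y. Lee, \emph{Deformation of a generically finite map to a hypersurface embedding}, J. Math. Pures Appl. \textbf{125} (2019), 175--188.

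\bibitem[DLT26]{DLT26} K. DeVleming, J. Li and S. Torres, \emph{Weighted projective degenerations of $\bP^n$}, arXiv:2606.21660.

\bibitem[DS24]{DS24} K. DeVleming and D. Stapleton, \emph{Smooth limits of plane curves of prime degree and Markov numbers}, J. \'Ec. polytech. Math. \textbf{11} (2024), 683--731.

\bibitem[EH87]{EH87} D. Eisenbud and J. Harris, \emph{On varieties of minimal degree (a centennial account)}, Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 1, Amer. Math. Soc., 1987, 3--13.

\bibitem[Fuj90]{Fuj90} T. Fujita, \emph{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser. \textbf{155}, Cambridge Univ. Press, 1990.

\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gri85]{Gri85} E. Griffin, \emph{Families of quintic surfaces and curves}, Compositio Math. \textbf{55} (1985), 33--62.

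\bibitem[HK57]{HK57} F. Hirzebruch and K. Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. \textbf{36} (1957), 201--216.

\bibitem[Hor75]{Hor75} E. Horikawa, \emph{On deformations of quintic surfaces}, Invent. Math. \textbf{31} (1975), 43--85.

\bibitem[KO73]{KO73} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LX26]{LX26} K. Liu and H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[Mor75]{Mor75} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[Nov65]{Nov65} S. P. Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Dokl. Akad. Nauk SSSR \textbf{163} (1965), 298--300.

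\bibitem[OS20]{OS20} J. C. Ottem and S. Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020), 140--158.

\end{thebibliography}

\end{document}
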